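\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\iso}{iso}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\rd}{\mathrm d}
\newcommand{\st}{{*}}

\title{Willmore tori of energy at most $8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that, up to M\"obius transformations, the Clifford torus is the only Willmore torus in Euclidean 3-space with energy at most $8\pi$. No symmetry or stability is assumed. The conservation laws of a Willmore torus single out a space form in which its B\"acklund transform closes up. A Dirac equation shows that this space form is the round sphere, and an oscillation argument along the nodal curves of the mean curvature shows that the torus is minimal in it. As applications, the minimal energy of tori with prescribed isoperimetric ratio is strictly increasing beyond the ratio of the Clifford torus, and the minimal energy in a conformal class has no local minimum below $8\pi$ other than the square class.
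\end{abstract}

\section{Introduction}\label{sec:intro}

An immersion $f:\Sigma\to\R^3$ of a closed surface has Willmore energy
\begin{equation*}
\W(f)=\int_\Sigma H^2\,\rd\mu,
\end{equation*}
where $H$ is half the sum of the principal curvatures and $\mu$ is the induced area measure. Critical points of $\W$ are called \emph{Willmore surfaces}. Since $\W$ is M\"obius invariant, we pass freely between $\R^3$ and $\mathbb S^3$. Every minimal surface in $\mathbb S^3$ is a Willmore surface. The basic example of genus one is the \emph{Clifford torus} $\mathbb S^1(1/\sqrt2)\times\mathbb S^1(1/\sqrt2)$, whose energy is $2\pi^2$.

This paper determines all Willmore tori up to the threshold $8\pi$. The proof of the following theorem is completed in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:main}
Let $f$ be a smooth Willmore immersion of a torus into $\R^3$ with
\begin{equation*}
\W(f)\le 8\pi.
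\end{equation*}
Then $f$ is an embedding, and its image is M\"obius equivalent to the Clifford torus.
\end{theorem}

Embeddedness alone does not give this conclusion. Indeed, \textsc{Pinkall}~\cite{Pin85} found embedded Willmore tori that are not M\"obius equivalent to any minimal surface.

Our first application concerns the isoperimetric constrained problem. Write $\iso(f)=\area(f)/\vol(f)^{2/3}$ and, for $\sigma>\sqrt[3]{36\pi}$, let $\beta_1(\sigma)$ be the infimum of $\W$ among tori with $\iso(f)=\sigma$. Using his Delaunay tori together with \cite{KMR14,MS23}, \textsc{Scharrer}~\cite[Corollary~1.3]{Sch22} proved that $\beta_1(\sigma)<8\pi$ and that the infimum is attained by a smooth embedding. The function $\beta_1$ is also known to be non-decreasing, see \cite{MS23,Sch22}. Let $\sigma_*$ be the supremum of the isoperimetric ratios of all M\"obius images of the Clifford torus in $\R^3$. By \cite{YC22,MM22}, its value is $2\sqrt2\,\pi^{2/3}$.

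\begin{corollary}\label{cor:iso}
The function $\beta_1$ is strictly increasing on $[\sigma_*,\infty)$. For $\sigma>\sigma_*$, no minimiser for $\beta_1(\sigma)$ is a Willmore surface; that is, the Lagrange multiplier never vanishes.
\end{corollary}

The second application concerns the conformally constrained problem. For a conformal class $\omega$ of tori, let $\mathcal M_{3,1}(\omega)$ be the infimum of $\W$ among conformal immersions into $\R^3$. \textsc{Kuwert--Sch\"atzle}~\cite{KS13} showed that it is attained by a smooth embedding whenever $\mathcal M_{3,1}(\omega)<8\pi$.

\begin{corollary}\label{cor:conf}
If $\mathcal M_{3,1}$ has a local minimum at $\omega$ and $\mathcal M_{3,1}(\omega)<8\pi$, then $\omega$ is the square class.
\end{corollary}

By the inequality of \textsc{Li--Yau}~\cite{LY82}, surfaces with energy below $8\pi$ are embedded, and most of the compactness theory for $\W$ operates in this range. It is therefore important to know which critical points lie there. For spheres, the answer is contained in the work of \textsc{Bryant}~\cite{Bry84}: only round spheres occur. This fact is what allowed \textsc{Kuwert--Sch\"atzle}~\cite{KS04} to prove that the Willmore flow of spheres with energy at most $8\pi$ converges to a round sphere.

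For tori, \textsc{Simon}~\cite{Sim93} proved that a minimiser exists, and \textsc{Marques--Neves}~\cite{MN14} identified it as the Clifford torus. \textsc{Ni--Wang}~\cite{NW26} have recently extended this to every codimension. Much less was known about the other critical points. Willmore tori with energy at most $8\pi-\delta$ form a compact set modulo M\"obius transformations \cite{KS04}. \textsc{Mondino--Nguyen}~\cite{MoN14} obtained the conclusion of Theorem~\ref{thm:main} for $\W\le2\pi^2+\varepsilon$, with a non-explicit $\varepsilon>0$. In the whole range below $8\pi$, it was known for tori of revolution, see \textsc{Dall'Acqua--M\"uller--Sch\"atzle--Spener}~\cite{DMSS24}, and for isothermic tori by \textsc{Heller--Heller--Ndiaye}~\cite{HHN21}. To our knowledge, the general case was open, even for stable tori; compare the stability conjectures of \textsc{Heller--Pedit}~\cite{HP18}.

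We prove that a Willmore torus with $\W\le8\pi$ is, after a M\"obius transformation, an embedded minimal torus in $\mathbb S^3$. The last step is then the solution of the Lawson conjecture by \textsc{Brendle}~\cite{Bre13}. The theorem of \textsc{Marques--Neves} is not used. Together with \cite{Sim93}, Theorem~\ref{thm:main} therefore gives a proof of the Willmore conjecture for tori without min-max theory, along a route envisaged in \cite{HP18}.

The argument starts from the conservation laws that come from M\"obius invariance, cf.\ \textsc{Rivi\`ere}~\cite{Riv08}. On a torus, the two fluxes commute. Hence they fix a point of the closed hyperbolic ball bounded by $\mathbb S^3$, and this point selects either a flat or a round metric (Section~\ref{sec:gauss}). If the mean curvature in that metric does not vanish identically, it is the first component of a second closed torus with the same energy (Section~\ref{sec:backlund}). In the flat case, this torus is the B\"acklund transform described by \textsc{Burstall--Ferus--Leschke--Pedit--Pinkall}~\cite{BFLPP02}, who also discuss its minimality in hyperbolic space. We exclude the flat case in Section~\ref{sec:dirac} by means of the spinorial Reilly formula, which \textsc{Hijazi--Montiel--Zhang}~\cite{HMZ01} used to reprove Alexandrov's theorem. In the round case, the energy is larger than twice the conformal length of the nodal set of the mean curvature. Estimates of this type are due to \textsc{Volkmann}~\cite{Vol16} and \textsc{Bernstein}~\cite{Ber22}. The main step, carried out in Section~\ref{sec:nodal}, is to show that this length is at least $4\pi$.

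Several questions remain. Theorem~\ref{thm:main} identifies the smooth limits of the Willmore flow of tori with initial energy at most $8\pi$, but it does not assert that the flow converges. We do not know the least energy of a Willmore torus other than the Clifford torus. Finally, in higher genus the fluxes need not have a common fixed point, so that the first step of the proof is special to tori.

\section{The conformal Gau{\ss} map}\label{sec:gauss}

Throughout, $T=\mathbb C/\Lambda$ is a flat torus with coordinate $z=x+iy$, and $f:T\to\mathbb S^3$ is a conformal Willmore immersion. The operators $\nabla$ and $\Delta$, as well as integrals over subsets of $T$, refer to the flat metric. For a $1$-form $\alpha$ we set
\begin{equation*}
\st\alpha(\partial_x)=\alpha(\partial_y),\qquad \st\alpha(\partial_y)=-\alpha(\partial_x).
\end{equation*}
Thus $\st\st\alpha=-\alpha$ and $\st\alpha\wedge\st\beta=\alpha\wedge\beta$.

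Let $N$ be the unit normal, write $\rd N=-\rd f\circ A$, and let $\mathring A=A-H\,\mathrm{id}$ be the trace free part of the shape operator. Denote by $\langle\cdot,\cdot\rangle$ the inner product of signature $(+,+,+,+,-)$ on $\R^{4,1}$. The light cone lift and the \emph{conformal Gau{\ss} map} of $f$ are
\begin{equation*}
F=(f,1),\qquad Y=(N+Hf,\,H).
\end{equation*}
From $\rd Y=(-\rd f\circ\mathring A,0)+F\,\rd H$ one obtains
\begin{equation}\label{eq:Y}
\langle Y,Y\rangle=1,\qquad \langle Y,F\rangle=\langle \rd Y,F\rangle=0,\qquad \langle \rd Y,\rd Y\rangle=\rho\,|\rd z|^2,
\end{equation}
where $\rho=\frac14(\kappa_1-\kappa_2)^2|f_x|^2$ and $\kappa_1,\kappa_2$ are the principal curvatures. By the Gau{\ss}--Bonnet theorem,
\begin{equation}\label{eq:energy}
\W(f)=\int_T\rho.
\end{equation}
We use two classical facts, see \cite{Bry84}. M\"obius transformations of $f$ act on $Y$ by Lorentz transformations, and the Willmore equation is equivalent to
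\begin{equation}\label{eq:harmonic}
LY=0,\qquad L:=\Delta+2\rho.
\end{equation}
Since $2\rho=\langle Y_x,Y_x\rangle+\langle Y_y,Y_y\rangle$, this is an analytic elliptic system. Hence $Y$ and $\rho$ are real analytic, and $\rho>0$ on a dense open set.

For a future directed vector $v\neq0$ with $\langle v,v\rangle\le0$, define
\begin{equation*}
\phi=-\langle Y,v\rangle,\qquad E=v^\perp/(v^\perp\cap\R v).
\end{equation*}
Then $L\phi=0$, and $E$ is a Euclidean vector space. Up to scaling and M\"obius transformations, there are two cases.

If $v$ is timelike, we may take $v=(0,0,0,0,1)$. Then $E=\R^4$, and $\phi$ is the mean curvature of $f$ in $\mathbb S^3$.

If $v$ is null, it represents a point $p\in\mathbb S^3$, from which we project stereographically. In terms of the Euclidean position, normal and mean curvature, again denoted by $f,N,H$, we then have $v=(0,0,0,-1,1)$ and
\begin{equation}\label{eq:euclidean}
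Y=\Bigl(N+Hf,\ \tfrac12H(1-|f|^2)-f\cdot N,\ \tfrac12H(1+|f|^2)+f\cdot N\Bigr).
\end{equation}
Thus $E=\R^3$, and $\phi$ is the Euclidean mean curvature.

In both cases the $1$-form $\phi\,\st\rd Y-Y\,\st\rd\phi$ takes values in $v^\perp$, and it is closed by \eqref{eq:harmonic}.

\begin{lemma}\label{lem:flux}
The vector $v$ can be chosen such that there is a map $h:T\to E$ with
\begin{equation}\label{eq:h}
\rd h=\phi\,\st\rd Y-Y\,\st\rd\phi.
\end{equation}
\end{lemma}

\begin{proof}
Write $Y^\flat=\langle Y,\cdot\rangle$. By \eqref{eq:harmonic}, the $\mathfrak{so}(4,1)$-valued form
\begin{equation*}
\Theta=\st\rd Y\,Y^\flat-Y\,\st\rd Y^\flat
\end{equation*}
is closed. Let $\mathcal F_1,\mathcal F_2$ be its periods along a basis of $\Lambda$. Since $\langle Y,Y\rangle=1$ and $\langle Y,\rd Y\rangle=0$, the matrix product
\begin{equation*}
\Theta\wedge\Theta=-\st\rd Y\wedge\st\rd Y^\flat=-\rd Y\wedge\rd Y^\flat
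\end{equation*}
is exact. Riemann's bilinear relation gives $[\mathcal F_1,\mathcal F_2]=\pm\int_T\Theta\wedge\Theta=0$.

The commuting flows $e^{t\mathcal F_1}$ and $e^{t\mathcal F_2}$ act on the closed ball of timelike and null lines, that is, on the closure of hyperbolic $4$-space. The fixed set of the first flow is the closure of a totally geodesic subspace, a boundary point, or a pair of boundary points. This set is invariant under the second flow, which fixes one of its points by Brouwer's theorem. We obtain $v$ with $\mathcal F_jv\in\R v$ for $j=1,2$. The right hand side of \eqref{eq:h} equals $-\Theta v$, so its periods vanish in $E$.
\end{proof}

From now on, $v$ and $h$ are as in Lemma~\ref{lem:flux}.

\section{The B\"acklund transform}\label{sec:backlund}

In this section we assume $\phi\not\equiv0$ and study the real analytic map
\begin{equation*}
g=(\phi,h):T\to\R\times E.
\end{equation*}
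Let $e_0=(1,0)$ and $\tau=\rho\phi^2+|\nabla\phi|^2$. Both $\phi$ and $\tau$ are non-zero on a dense open set.

\subsection{Conformality and energy}

Equation \eqref{eq:h} reads
\begin{equation*}
h_x=\phi Y_y-\phi_yY,\qquad h_y=-\phi Y_x+\phi_xY.
\end{equation*}
By \eqref{eq:Y}, we have $|h_x|^2=\rho\phi^2+\phi_y^2$, $|h_y|^2=\rho\phi^2+\phi_x^2$ and $h_x\cdot h_y=-\phi_x\phi_y$. Therefore,
\begin{equation*}
|g_x|^2=|g_y|^2=\tau,\qquad g_x\cdot g_y=0.
\end{equation*}
So $g$ is a conformal immersion on $\{\tau>0\}$. There we write $\perp$ for the projection to its normal space and $\vec H=\Delta g/(2\tau)$ for its mean curvature vector. Differentiating once more,
\begin{equation*}
\Delta g=2\bigl(-\rho\phi,\ \phi_xY_y-\phi_yY_x\bigr).
\end{equation*}
Hence $|\Delta g|^2=4\rho\tau$ and $\tau e_0^\perp=\tau e_0-\phi_xg_x-\phi_yg_y=-\frac12\phi\,\Delta g$. In other words,
\begin{equation}\label{eq:Hg}
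|\vec H|^2\tau=\rho,\qquad e_0^\perp=-\phi\vec H.
\end{equation}
The first identity says that $g$ and $f$ have the same Willmore energy. The second says that $g$ is minimal for the hyperbolic metrics on the two half spaces.

\subsection{Monotonicity}

\begin{lemma}\label{lem:mono}
For each $q\in\R\times E$, the function
\begin{equation*}
R_q:=\Delta\log|g-q|+\tfrac12\rho
\end{equation*}
is non-negative on $T\setminus g^{-1}(q)$, and it does not vanish identically on any non-empty open set.
\end{lemma}

\begin{proof}
On the dense set where $\tau>0$, conformality and \eqref{eq:Hg} give
\begin{equation*}
R_q=2\tau\left|\frac{(g-q)^\perp}{|g-q|^2}+\frac{\vec H}2\right|^2\ge0.
\end{equation*}
Suppose that $R_q=0$ on an open set. After shrinking it, we may assume that $\phi$, $\rho$ and $\tau$ have no zeros there, and that $g-q$ is nowhere parallel to $e_0$. Then $(g-q)^\perp=-\frac12|g-q|^2\vec H$. By \eqref{eq:Hg}, the nowhere vanishing field
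\begin{equation*}
\Xi=2\phi\,(g-q)-|g-q|^2e_0
\end{equation*}
is tangent to $g$. Let $\mathrm{II}$ be the second fundamental form of $g$. Differentiating $\Xi$ along a tangent vector $X$ and taking the normal part yields
\begin{equation*}
\mathrm{II}(X,\Xi)=2(X\cdot e_0)\,(g-q)^\perp-2\bigl(X\cdot(g-q)\bigr)\,e_0^\perp=(X\cdot\Xi)\,\vec H.
\end{equation*}
Thus the trace free part of $\mathrm{II}$ has a kernel. In dimension two, it must then vanish. Hence $g_{zz}=\alpha g_z$ for some function $\alpha$.

Since $h_z=i(\phi Y_z-\phi_zY)$ and $h_{zz}=i(\phi Y_{zz}-\phi_{zz}Y)$, it follows that $Y_{zz}-\alpha Y_z$ is a multiple of $v$. By \eqref{eq:Y} this vector is orthogonal to $Y$, whereas $\langle v,Y\rangle=-\phi\ne0$. So $Y_{zz}=\alpha Y_z$. Pairing with $F$, we get
\begin{equation*}
0=\langle Y_{zz},F\rangle=-\langle Y_z,F_z\rangle=\rd f(\mathring A\,\partial_z)\cdot f_z.
\end{equation*}
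This means $\mathring A=0$, contradicting $\rho>0$.
\end{proof}

\begin{lemma}\label{lem:embedded}
If $\W(f)\le8\pi$, then $g$ is an embedding. In particular, $\nabla\phi\ne0$ on the nodal set
\begin{equation*}
\Gamma:=\{\phi=0\}.
\end{equation*}
\end{lemma}

\begin{proof}
This is the argument of \textsc{Li--Yau} in the form given by \textsc{Simon}~\cite{Sim93}. Let $u=\log|g-q|$. By Lemma~\ref{lem:mono}, adding a smooth function makes $u$ locally subharmonic away from the closed set $\{u=-\infty\}$, and hence also across it. Therefore $\Delta u+\frac12\rho$ is a positive measure on $T$, and its total mass is $\frac12\W(f)\le4\pi$ by \eqref{eq:energy}.

If $g-q$ vanishes to order at least $k$ at $z_0$, then $u\le k\log|z-z_0|+C$ near $z_0$, so the measure has an atom of mass at least $2\pi k$ there. Away from $g^{-1}(q)$ it has density $R_q\not\equiv0$. The atoms thus have total mass less than $4\pi$. Consequently, $g$ has neither double points nor zeros of $\rd g$. On $\Gamma$ we have $|\nabla\phi|^2=\tau>0$.
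\end{proof}

\subsection{Conformal length}

Assume $\W(f)\le8\pi$. Since $\int_T\rho\phi=0$, the function $\phi$ changes sign. So $\Gamma$ is a non-empty finite union of disjoint analytic closed curves, and $\phi$ has opposite signs on the two sides of each. The components of $T\setminus\Gamma$ are called \emph{nodal domains}.

For a point $o=(t,\xi)$ with $t>0$ and $\xi\in E$, and for a union $\gamma$ of components of $\Gamma$, define
\begin{equation*}
\mathcal L_o(\gamma)=\int_\gamma\frac{2t\,|\rd h|}{|h-\xi|^2+t^2}.
\end{equation*}

\begin{lemma}\label{lem:length}
For each nodal domain $\Omega$ and each $o$, there holds $\int_\Omega\rho>\mathcal L_o(\partial\Omega)$.
\end{lemma}

\begin{proof}
Suppose that $\phi>0$ in $\Omega$, and let $q=(-t,\xi)$. Denote by $\nu$ the outer normal and by $s$ the arc length of $\partial\Omega$. On $\Gamma$ we have $\rd h=-Y\,\st\rd\phi$. Hence $\partial_\nu h=0$ and $|\partial_sh|=|\nabla\phi|=-\partial_\nu\phi$. By Lemma~\ref{lem:mono},
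\begin{equation*}
-\frac12\int_\Omega\rho<\int_{\partial\Omega}\partial_\nu\log|g-q|\,\rd s=\int_{\partial\Omega}\frac{t\,\partial_\nu\phi}{|h-\xi|^2+t^2}\,\rd s=-\frac12\mathcal L_o(\partial\Omega).
\end{equation*}
If $\phi<0$ in $\Omega$, take $q=(t,\xi)$ instead.
\end{proof}

\section{The Dirac equation on embedded surfaces}\label{sec:dirac}

We identify $\R^3$ with the imaginary quaternions $\Im\mathbb H$, with basis $e_1,e_2,e_3$. For an immersion $f$ into $\R^3$ and an $\mathbb H$-valued function $\lambda$, the equation $\rd f\wedge\rd\lambda=0$ is the Dirac equation whose potential is the mean curvature, see \textsc{Kamberov--Pedit--Pinkall}~\cite{KPP98}. The next lemma combines the Reilly formula used in \cite{HMZ01}, applied on both sides of the surface, with the Plemelj decomposition.

\begin{lemma}\label{lem:dirac}
Let $\Sigma\subset\R^3$ be a closed, connected, smoothly embedded surface with inclusion map $f$. If $\lambda:\Sigma\to\mathbb H$ is smooth and $\rd f\wedge\rd\lambda=0$, then $\lambda$ is constant.
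\end{lemma}

\begin{proof}
Let $U_+$ and $U_-$ be the bounded and the unbounded component of $\R^3\setminus\Sigma$, and orient $\Sigma$ as the boundary of $U_+$. For smooth $\mathbb H$-valued functions $\alpha,\beta$ on $\Sigma$, set
\begin{equation*}
B(\alpha,\beta)=\Re\int_\Sigma\bar\alpha\,\rd f\wedge\rd\beta.
\end{equation*}
Integrating $\rd(\bar\alpha\,\rd f\,\beta)$ over $\Sigma$ and conjugating shows that $B$ is symmetric.

Let $D=\sum_ae_a\partial_a$, and write $\mathbf x=\sum_ax_ae_a$ for the position in $\R^3$. For a function $\alpha$ on an open subset of $\R^3$, expanding $|D\alpha|^2$ gives
\begin{equation}\label{eq:reilly}
\begin{split}
\Re\,\rd(\bar\alpha\,\rd\mathbf x\wedge\rd\alpha)&=\sum_{a,b,c}\epsilon_{abc}\Re(\partial_a\bar\alpha\,e_b\,\partial_c\alpha)\,\rd x_1\wedge\rd x_2\wedge\rd x_3\\
&=\bigl(|D\alpha|^2-|\nabla\alpha|^2\bigr)\,\rd x_1\wedge\rd x_2\wedge\rd x_3.
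\end{split}
\end{equation}
With $n$ the outer unit normal, let $\lambda_\pm$ be the restrictions to $U_\pm$ of the Cauchy integral
\begin{equation*}
\mathbf x\mapsto\frac1{4\pi}\int_\Sigma\frac{\overline{f-\mathbf x}}{|f-\mathbf x|^3}\,n\,\lambda\,\rd\mu.
\end{equation*}
We use its standard properties, see for instance \cite{GM91}. The functions $\lambda_\pm$ are smooth up to $\Sigma$ and satisfy $D\lambda_\pm=0$. At infinity, $\lambda_-=O(|\mathbf x|^{-2})$ and $\nabla\lambda_-=O(|\mathbf x|^{-3})$. On $\Sigma$, the jump relation $\lambda_+-\lambda_-=\lambda$ holds.

By \eqref{eq:reilly} and Stokes' theorem, $B(\lambda_\pm,\lambda_\pm)=\mp\int_{U_\pm}|\nabla\lambda_\pm|^2$. By hypothesis, $B(\cdot,\lambda)=0$. Consequently,
\begin{equation*}
0=B(\lambda_++\lambda_-,\lambda_+-\lambda_-)=-\int_{U_+}|\nabla\lambda_+|^2-\int_{U_-}|\nabla\lambda_-|^2.
\end{equation*}
Thus $\lambda_+$ and $\lambda_-$ are constant, and so is $\lambda$.
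\end{proof}

We also recall how the energy behaves under stereographic projection from a point $p\in\mathbb S^3$. If $\tilde f$ is the projected surface, then, by \cite{LY82,Kus89},
\begin{equation}\label{eq:inversion}
\W(f)=\W(\tilde f)+4\pi\,\#f^{-1}(p).
\end{equation}

\begin{proposition}\label{prop:timelike}
If $f$ is an embedding with $\W(f)\le8\pi$, then $v$ is timelike.
\end{proposition}

\begin{proof}
Suppose that $v$ is null, and let $p\in\mathbb S^3$ be the corresponding point. If $\phi\equiv0$, the projected surface is minimal, and \eqref{eq:inversion} gives $\W(f)\le4\pi$. This is impossible for a torus. So $\phi\not\equiv0$, and Section~\ref{sec:backlund} applies.

If $p=f(z_0)$, then $v$ is a multiple of $F(z_0)$. By \eqref{eq:Y}, both $\phi$ and $\rd\phi$ vanish at $z_0$, contradicting Lemma~\ref{lem:embedded}. Hence $p\notin f(T)$, and the projected surface is a closed embedded torus in $\R^3$.

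We use the Euclidean notation of \eqref{eq:euclidean}. After a reflection of $\R^3$ if necessary, $f_y=N\times f_x$. In quaternionic terms,
\begin{equation*}
\st\rd f=N\,\rd f=-\rd f\,N.
\end{equation*}
The form $\vartheta=\rd N+H\,\rd f=-\rd f\circ\mathring A$ satisfies $\st\vartheta=-N\vartheta$. By \eqref{eq:euclidean} and \eqref{eq:h},
\begin{equation*}
\rd h=H\,\st\vartheta-N\,\st\rd H.
\end{equation*}
For the quaternion valued function $\lambda=h-H$, it follows that
\begin{equation*}
\st\rd\lambda=-H\vartheta+N\,\rd H-\st\rd H=-N\,\rd\lambda.
\end{equation*}
Therefore $(\rd f\wedge\rd\lambda)(\partial_x,\partial_y)=f_x\lambda_y-f_y\lambda_x=-(f_xN+Nf_x)\lambda_x=0$. By Lemma~\ref{lem:dirac}, $\lambda$ is constant. Then $g=(H,h)$ is constant, contradicting Lemma~\ref{lem:embedded}.
\end{proof}

\section{Nodal curves of the mean curvature}\label{sec:nodal}

This section is devoted to the following result.

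\begin{proposition}\label{prop:minimal}
If $v$ is timelike and $\W(f)\le8\pi$, then $\phi\equiv0$.
\end{proposition}

We argue by contradiction and assume $\phi\not\equiv0$ throughout the section, so that Section~\ref{sec:backlund} applies. Normalise $\langle v,v\rangle=-1$ and write $Y=Z+\phi v$ with $Z:T\to E=v^\perp$. Then
\begin{equation}\label{eq:hZ}
\rd h=\phi\,\st\rd Z-Z\,\st\rd\phi,\qquad Z\cdot\rd h=\langle Y,\rd h\rangle=-\st\rd\phi.
\end{equation}

\subsection{Spheres orthogonal to the boundary}

Let $\mathcal P$ be the space of polynomials on $\R\times E$ of the form
\begin{equation*}
P(s,\zeta)=c+a\cdot\zeta+b\,(s^2+|\zeta|^2),\qquad a\in E,\quad b,c\in\R.
\end{equation*}

\begin{lemma}\label{lem:conjugate}
For $P\in\mathcal P$ and $u=P\circ g$, there is a smooth function $\psi:T\to\R$ such that
\begin{equation}\label{eq:conjugate}
\st\rd u=\psi\,\rd\phi-\phi\,\rd\psi.
\end{equation}
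\end{lemma}

\begin{proof}
Take $\psi=(a+2bh)\cdot Z$. By \eqref{eq:hZ},
\begin{align*}
\st\rd u&=(a+2bh)\cdot(Z\,\rd\phi-\phi\,\rd Z)+2b\phi\,\st\rd\phi\\
&=\psi\,\rd\phi-\phi\,\rd\psi+2b\phi\,(Z\cdot\rd h+\st\rd\phi),
\end{align*}
and the last term vanishes.
\end{proof}

For $o=(t,\xi)$ with $t>0$, let $\mathcal P_o=\{P\in\mathcal P\mid P(o)=0\}$. Its elements are
\begin{equation*}
P(s,\zeta)=2t\,a\cdot(\zeta-\xi)+b\,(s^2+|\zeta-\xi|^2-t^2),\qquad (a,b)\in E\times\R.
\end{equation*}
The number $\mathcal L_o(\gamma)$ is the length of the image of $h|_\gamma$ under the inverse stereographic projection
\begin{equation*}
E\to\mathbb S^4,\qquad\zeta\mapsto\frac{\bigl(2t(\zeta-\xi),\ |\zeta-\xi|^2-t^2\bigr)}{|\zeta-\xi|^2+t^2}.
\end{equation*}
This map takes the zero set of $P(0,\cdot)$ to the great sphere orthogonal to $(a,b)$. Crofton's formula therefore gives
\begin{equation}\label{eq:crofton}
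\mathcal L_o(\gamma)=\pi\cdot\bigl(\text{mean number of zeros of $P\circ g$ on $\gamma$}\bigr),
\end{equation}
where the mean is taken over $P\in\mathcal P_o$ with $|a|^2+b^2=1$. By Sard's theorem, for almost every such $P$ all zeros of $P\circ g|_\Gamma$ are simple.

Given a probability measure $m$ on $\Gamma$, define its \emph{centre} $o=(t,\xi)$ by
\begin{equation*}
\xi=\int h\,\rd m,\qquad t=\Bigl(\int|h-\xi|^2\,\rd m\Bigr)^{1/2}.
\end{equation*}
Since $h$ is injective on $\Gamma$, we have $t>0$ unless $m$ is a Dirac measure. Moreover,
\begin{equation}\label{eq:centre}
P(o)=\int P\circ g\,\rd m\qquad\text{for all }P\in\mathcal P.
\end{equation}

Suppose that $m$ is supported in a single component $\gamma$ of $\Gamma$, and that $t>0$. By \eqref{eq:centre}, every $P\in\mathcal P_o$ gives a zero of $P\circ g$ on the closed curve $\gamma$. Almost every $P$ then gives at least two. Hence, by \eqref{eq:crofton},
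\begin{equation}\label{eq:2pi}
\mathcal L_o(\gamma)\ge2\pi.
\end{equation}

\subsection{Domains with two boundary curves}

\begin{lemma}\label{lem:two}
If a nodal domain $\Omega$ has exactly two boundary components, then $\mathcal L_o(\Gamma)\ge4\pi$ for some $o$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\gamma_2$ be the boundary components, and let $K_j\subset E\times\R$ be the convex hull of the image of $\gamma_j$ under $(h,|h|^2)$.

Suppose that the compact sets $K_1$ and $K_2$ are disjoint. A separating affine function yields $P\in\mathcal P$ such that $u=P\circ g$ is positive on $\gamma_1$ and negative on $\gamma_2$. After adding a small constant, $0$ is a regular value of $u$. The set $\{u=0\}\cap\Omega$ is then a non-empty compact one-dimensional manifold, so it contains a closed curve. Along this curve $\phi\ne0$, and by \eqref{eq:conjugate} the form
\begin{equation*}
\rd(\psi/\phi)=-\phi^{-2}\,\st\rd u
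\end{equation*}
does not vanish on any non-zero tangent vector. So $\psi/\phi$ is strictly monotone along a closed curve, which is absurd.

Hence $K_1\cap K_2\ne\emptyset$. This means that there are probability measures on $\gamma_1$ and on $\gamma_2$ with the same centre $o=(t,\xi)$. As $h(\gamma_1)$ and $h(\gamma_2)$ are disjoint by Lemma~\ref{lem:embedded}, we have $t>0$. Now apply \eqref{eq:2pi} to both curves.
\end{proof}

\subsection{A connected nodal set}

\begin{lemma}\label{lem:one}
If $\Gamma$ is connected, then $\mathcal L_o(\Gamma)\ge4\pi$ for some $o$.
\end{lemma}

\begin{proof}
The curve $\Gamma$ separates $T$. Therefore one of the two nodal domains, call it $\Omega$, is a torus with a disc removed, and $H_1(\Omega)\to H_1(T)$ is an isomorphism. We construct a measure on $\Gamma$ whose centre has the required property.

\medskip
\emph{Step 1: Two closed forms.} Since $\phi$ has no zeros in $\Omega$, it spans the kernel of $L$ on $\Omega$ with Dirichlet boundary conditions. Let $\ell:\mathbb C\to\R$ be real linear. Because
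\begin{equation*}
\int_\Omega2\phi\,\nabla\phi\cdot\nabla\ell=\int_\Omega\Div(\phi^2\nabla\ell)=0,
\end{equation*}
the Fredholm alternative provides a solution of
\begin{equation*}
L\chi=-2\nabla\phi\cdot\nabla\ell\quad\text{in }\Omega,\qquad\chi=0\quad\text{on }\Gamma,
\end{equation*}
unique up to multiples of $\phi$. All data are real analytic, so $\chi$ is analytic up to the boundary \cite{MN57}. As $\nabla\phi\ne0$ on $\Gamma$, the same holds for $\chi/\phi$. Define
\begin{equation*}
w=\ell+\chi/\phi,\qquad\eta_\ell=\rd w.
\end{equation*}
The function $w$ is multivalued, but $\eta_\ell$ is a well defined closed form on $\overline\Omega$ that depends linearly on $\ell$. If $\ell\ne0$, it has a non-zero period, and so it does not vanish on any open set. Locally $L(\phi w)=0$. Together with $L\phi=0$, this gives
\begin{equation}\label{eq:w}
\Div(\phi^2\nabla w)=0,\qquad\text{that is,}\qquad\phi\,\Delta w+2\nabla\phi\cdot\nabla w=0.
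\end{equation}
In particular, $\nabla w$ is tangent to $\Gamma$.

\medskip
\emph{Step 2: Orthogonality.} Let $u=P\circ g$ with $P\in\mathcal P$. By \eqref{eq:w}, the form $\phi^2\,\st\eta_\ell$ is closed. With \eqref{eq:conjugate} we obtain
\begin{equation*}
\rd u\wedge\eta_\ell=\st\rd u\wedge\st\eta_\ell=-\rd(\psi/\phi)\wedge\phi^2\,\st\eta_\ell=-\rd(\psi\phi\,\st\eta_\ell).
\end{equation*}
Since $\phi=0$ on $\Gamma$, Stokes' theorem yields
\begin{equation}\label{eq:orthogonal}
\int_\Gamma(P\circ g)\,\eta_\ell=0\qquad\text{for all }P\in\mathcal P.
\end{equation}

\medskip
\emph{Step 3: For $\ell\ne0$, the restriction $\eta_\ell|_\Gamma$ has exactly two zeros, and both are simple.} The vector field $\nabla w$ is tangent to $\Gamma$. It therefore extends by reflection to a continuous vector field on the double of $\Omega$, a closed surface of Euler characteristic $-2$. We compute the index at each zero $z_0\in\overline\Omega$.

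Choose a branch of $w$ with $w(z_0)=0$, and a holomorphic coordinate centred at $z_0$. Since $L(\phi w)=0$, the leading Taylor term of $\phi w$ is a harmonic homogeneous polynomial, of degree $n$ say.

If $z_0\in\Omega$, then $n\ge2$. The zero is isolated and has index $1-n<0$.

If $z_0\in\Gamma$, we choose the coordinate such that $\Omega=\{y>0\}$ locally. Then $n\ge3$, and the leading term vanishes on $\{y=0\}$, so it is a multiple of $\Im z^n$. In polar coordinates $z=re^{i\varphi}$, the leading term of $w$ is thus a non-zero multiple of
\begin{equation*}
\frac{\Im z^n}{y}=r^{n-1}\,\frac{\sin n\varphi}{\sin\varphi}.
\end{equation*}
This polynomial is even in $y$ and has exactly $2(n-1)$ zeros on the unit circle, all of them simple. Hence its gradient has an isolated zero of index $1-(n-1)=2-n$, and the same is true of the reflected field. On $\{y=0\}$ the polynomial equals $nx^{n-1}$. So $\eta_\ell|_\Gamma$ has a zero of order exactly $n-2$ at $z_0$.

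By the Poincar\'e--Hopf theorem, the orders of the zeros of $\eta_\ell|_\Gamma$ add up to at most $2$. On the other hand, $\int_\Gamma\eta_\ell=0$ by \eqref{eq:orthogonal}, so there are at least two distinct zeros. This proves the claim.

\medskip
\emph{Step 4: The measure.} Taking $\ell=x$ and $\ell=y$, write
\begin{equation*}
(\eta_x+i\eta_y)|_\Gamma=\kappa\,\rd s,
\end{equation*}
where $s$ is the arc length and $\kappa:\Gamma\to\mathbb C$. If $\kappa$ had a zero, some non-trivial real combination of $\Re\kappa$ and $\Im\kappa$ would vanish there to second order, contrary to Step~3. Thus $\kappa=|\kappa|e^{i\theta}$ with a smooth map $\theta:\Gamma\to\R/2\pi\mathbb Z$. By Step~3, each function $\sin(\theta-\theta_0)$ has exactly two zeros on $\Gamma$, both simple. It follows that $\theta$ is a diffeomorphism.

Let $m$ be the probability measure proportional to $|\kappa|\,\rd s$, and let $o$ be its centre. For $P\in\mathcal P_o$ and $u=P\circ g$, equations \eqref{eq:centre} and \eqref{eq:orthogonal} state that
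\begin{equation}\label{eq:hurwitz}
\int_\Gamma u\,\rd m=\int_\Gamma u\cos\theta\,\rd m=\int_\Gamma u\sin\theta\,\rd m=0.
\end{equation}
We conclude as in the Sturm--Hurwitz theorem. Suppose that all zeros of $u|_\Gamma$ are simple and that there are fewer than four. Then there are none or two. In either case, some combination of $1$, $\cos\theta$ and $\sin\theta$ has the same sign as $u$ at every point of $\Gamma$, contradicting \eqref{eq:hurwitz}. So almost every $P\in\mathcal P_o$ gives at least four zeros, and \eqref{eq:crofton} implies $\mathcal L_o(\Gamma)\ge4\pi$.
\end{proof}

\subsection{Energy computation}

\textbf{Proof of Proposition~\ref{prop:minimal}.}
Let $\Omega$ be a nodal domain, and let $o$ be the centre of the normalised arc length measure on one of its boundary curves. Lemma~\ref{lem:length} and \eqref{eq:2pi} give $\int_\Omega\rho>2\pi$. As $\W(f)\le8\pi$, there are at most three nodal domains.

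Consider the graph whose vertices are the nodal domains and whose edges are the components of $\Gamma$. It is connected and bipartite. Its first Betti number is at most the genus of $T$, which is one. So it is one of the following: a single edge, a double edge, a path with two edges, or a path with two edges one of which is doubled.

In the first case, Lemma~\ref{lem:one} applies. In the other cases some vertex has degree two, and Lemma~\ref{lem:two} applies. Hence there is a point $o$ with $\mathcal L_o(\Gamma)\ge4\pi$. Every component of $\Gamma$ borders two nodal domains. Therefore, by \eqref{eq:energy} and Lemma~\ref{lem:length},
\begin{equation*}
\W(f)=\sum_\Omega\int_\Omega\rho>\sum_\Omega\mathcal L_o(\partial\Omega)=2\mathcal L_o(\Gamma)\ge8\pi.
\end{equation*}
This contradiction shows that $\phi\equiv0$.\qed

\section{Uniqueness of the Clifford torus}\label{sec:proofs}

Two classification results are needed. By \textsc{Schoen}~\cite{Sch83}, a complete connected minimal surface in $\R^3$ with finite total curvature and exactly two ends, both embedded, is a catenoid. By \textsc{Brendle}~\cite{Bre13}, an embedded minimal torus in $\mathbb S^3$ is congruent to the Clifford torus.

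\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
By uniformisation, we may regard $f$ as a conformal immersion $T=\mathbb C/\Lambda\to\mathbb S^3$.

Suppose that some point $p$ has more than one preimage. By \eqref{eq:inversion} and $\W(f)\le8\pi$, it has exactly two, and the stereographic projection from $p$ is minimal. This projection is a complete minimal surface of genus one with finite total curvature and two embedded ends, which contradicts Schoen's theorem. Hence $f$ is an embedding.

Choose $v$ as in Lemma~\ref{lem:flux}. By Proposition~\ref{prop:timelike} it is timelike. After a M\"obius transformation, $\phi$ is therefore the mean curvature of $f$ in $\mathbb S^3$, and it vanishes by Proposition~\ref{prop:minimal}. So $f(T)$ is an embedded minimal torus, and Brendle's theorem completes the proof.\qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor:iso}.}
Let $\sigma>\sigma_*$, and let $f$ be a minimiser for $\beta_1(\sigma)$. Then $\W(f)<8\pi$ by \cite{Sch22}. By the definition of $\sigma_*$, the image of $f$ is not M\"obius equivalent to the Clifford torus. Theorem~\ref{thm:main} shows that $f$ is not a Willmore surface.

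Now suppose that $\beta_1(\sigma')=\beta_1(\sigma)$ for some $\sigma'\in[\sigma_*,\sigma)$. Every immersion $\tilde f$ that is smoothly close to $f$ satisfies $\sigma'<\iso(\tilde f)<\infty$. As $\beta_1$ is non-decreasing,
\begin{equation*}
\W(\tilde f)\ge\beta_1(\iso(\tilde f))\ge\beta_1(\sigma')=\W(f).
\end{equation*}
Thus $f$ is a local minimiser without constraint, and hence a Willmore surface. This is a contradiction.\qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor:conf}.}
By \cite{KS13}, there is a smooth immersion $f$ of class $\omega$ with $\W(f)=\mathcal M_{3,1}(\omega)<8\pi$. The conformal class depends continuously on the immersion. Since $\omega$ is a local minimum of $\mathcal M_{3,1}$, all immersions smoothly close to $f$ have energy at least $\W(f)$. So $f$ is a Willmore torus. By Theorem~\ref{thm:main} it is M\"obius equivalent to the Clifford torus, whose conformal class is the square one.\qed

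\begin{thebibliography}{BFLPP02}

\bibitem[Ber22]{Ber22}
J.~Bernstein.
\newblock A sharp isoperimetric property of the renormalized area of a minimal surface in hyperbolic space.
\newblock {\em Proc. Amer. Math. Soc.}, 150, 2022.

\bibitem[BFLPP02]{BFLPP02}
F.~Burstall, D.~Ferus, K.~Leschke, F.~Pedit, and U.~Pinkall.
\newblock {\em Conformal geometry of surfaces in $S^4$ and quaternions}.
\newblock Lecture Notes in Mathematics 1772. Springer, 2002.

\bibitem[Bre13]{Bre13}
S.~Brendle.
\newblock Embedded minimal tori in $S^3$ and the Lawson conjecture.
\newblock {\em Acta Math.}, 211:177--190, 2013.

\bibitem[Bry84]{Bry84}
R.~Bryant.
\newblock A duality theorem for Willmore surfaces.
\newblock {\em J. Differential Geom.}, 20:23--53, 1984.

\bibitem[DMSS24]{DMSS24}
A.~Dall'Acqua, M.~M\"uller, R.~Sch\"atzle, and A.~Spener.
\newblock The Willmore flow of tori of revolution.
\newblock {\em Anal. PDE}, 17, 2024. arXiv:2005.13500.

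\bibitem[GM91]{GM91}
J.~Gilbert and M.~Murray.
\newblock {\em Clifford algebras and Dirac operators in harmonic analysis}.
\newblock Cambridge University Press, 1991.

\bibitem[HHN21]{HHN21}
L.~Heller, S.~Heller, and C.~B. Ndiaye.
\newblock Isothermic constrained Willmore tori in 3-space.
\newblock {\em Ann. Global Anal. Geom.}, 60, 2021. arXiv:1903.11823.

\bibitem[HMZ01]{HMZ01}
O.~Hijazi, S.~Montiel, and X.~Zhang.
\newblock Dirac operator on embedded hypersurfaces.
\newblock {\em Math. Res. Lett.}, 8:195--208, 2001.

\bibitem[HP18]{HP18}
L.~Heller and F.~Pedit.
\newblock Towards a constrained Willmore conjecture.
\newblock In {\em Willmore energy and Willmore conjecture}. CRC Press, 2018. arXiv:1705.03217.

\bibitem[KMR14]{KMR14}
L.~Keller, A.~Mondino, and T.~Rivi\`ere.
\newblock Embedded surfaces of arbitrary genus minimizing the Willmore energy under isoperimetric constraint.
\newblock {\em Arch. Ration. Mech. Anal.}, 212:645--682, 2014.

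\bibitem[KPP98]{KPP98}
G.~Kamberov, F.~Pedit, and U.~Pinkall.
\newblock Bonnet pairs and isothermic surfaces.
\newblock {\em Duke Math. J.}, 92:637--644, 1998.

\bibitem[KS04]{KS04}
E.~Kuwert and R.~Sch\"atzle.
\newblock Removability of point singularities of Willmore surfaces.
\newblock {\em Ann. of Math. (2)}, 160:315--357, 2004.

\bibitem[KS13]{KS13}
E.~Kuwert and R.~Sch\"atzle.
\newblock Minimizers of the Willmore functional under fixed conformal class.
\newblock {\em J. Differential Geom.}, 93:471--530, 2013.

\bibitem[Kus89]{Kus89}
R.~Kusner.
\newblock Comparison surfaces for the Willmore problem.
\newblock {\em Pacific J. Math.}, 138:317--345, 1989.

\bibitem[LY82]{LY82}
P.~Li and S.-T. Yau.
\newblock A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces.
\newblock {\em Invent. Math.}, 69:269--291, 1982.

\bibitem[MM22]{MM22}
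S.~Melczer and M.~Mezzarobba.
\newblock Sequence positivity through numeric analytic continuation: uniqueness of the Canham model for biomembranes.
\newblock {\em Comb. Theory}, 2, 2022.

\bibitem[MN57]{MN57}
C.~B. Morrey and L.~Nirenberg.
\newblock On the analyticity of the solutions of linear elliptic systems of partial differential equations.
\newblock {\em Comm. Pure Appl. Math.}, 10:271--290, 1957.

\bibitem[MN14]{MN14}
F.~C. Marques and A.~Neves.
\newblock Min-max theory and the Willmore conjecture.
\newblock {\em Ann. of Math. (2)}, 179:683--782, 2014.

\bibitem[MoN14]{MoN14}
A.~Mondino and H.~T. Nguyen.
\newblock A gap theorem for Willmore tori and an application to the Willmore flow.
\newblock {\em Nonlinear Anal.}, 102:220--225, 2014.

\bibitem[MS23]{MS23}
A.~Mondino and C.~Scharrer.
\newblock A strict inequality for the minimization of the Willmore functional under isoperimetric constraint.
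\newblock {\em Adv. Calc. Var.}, 16, 2023.

\bibitem[NW26]{NW26}
R.~Ni and P.~Wang.
\newblock The Willmore conjecture for $2$-tori in the $n$-sphere.
\newblock arXiv:2612.14351, 2026.

\bibitem[Pin85]{Pin85}
U.~Pinkall.
\newblock Hopf tori in $S^3$.
\newblock {\em Invent. Math.}, 81:379--386, 1985.

\bibitem[Riv08]{Riv08}
T.~Rivi\`ere.
\newblock Analysis aspects of Willmore surfaces.
\newblock {\em Invent. Math.}, 174:1--45, 2008.

\bibitem[Sch83]{Sch83}
R.~Schoen.
\newblock Uniqueness, symmetry, and embeddedness of minimal surfaces.
\newblock {\em J. Differential Geom.}, 18:791--809, 1983.

\bibitem[Sch22]{Sch22}
C.~Scharrer.
\newblock Embedded Delaunay tori and their Willmore energy.
\newblock {\em Nonlinear Anal.}, 223, 2022. arXiv:2102.04947.

\bibitem[Sim93]{Sim93}
L.~Simon.
\newblock Existence of surfaces minimizing the Willmore functional.
\newblock {\em Comm. Anal. Geom.}, 1:281--326, 1993.

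\bibitem[Vol16]{Vol16}
A.~Volkmann.
\newblock A monotonicity formula for free boundary surfaces with respect to the unit ball.
\newblock {\em Comm. Anal. Geom.}, 24:195--221, 2016.

\bibitem[YC22]{YC22}
T.~Yu and J.~Chen.
\newblock Uniqueness of Clifford torus with prescribed isoperimetric ratio.
\newblock {\em Proc. Amer. Math. Soc.}, 150:1749--1765, 2022.

\end{thebibliography}
\end{document}
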